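\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Scattering for mass critical Schr\"odinger flows]{Large data scattering for mass critical Schr\"odinger flows in scaling critical electromagnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 35J10, 35B40.}
\keywords{Nonlinear Schr\"odinger equation, inverse square potential, Aharonov--Bohm field, scattering}

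\begin{abstract}
Let $H(A,a)$ be a Schr\"odinger hamiltonian on $\R^n$, $n\geq2$, with a scaling critical electromagnetic potential of arbitrary size, satisfying a Hardy inequality. We prove that every $L^2$ solution of $i\partial_tu=H(A,a)u+|u|^{4/n}u$ is global and scatters. For the focusing equation we prove the same below a mass threshold, which is sharp. No symmetry of the data or of the potential is required. The result covers the inverse square potential for all couplings above the Hardy constant, and the cubic equation in an Aharonov--Bohm field.
\end{abstract}

\maketitle

\section{\bf Introduction}

We study the long time behaviour of nonlinear waves governed by the operator
\begin{equation}\label{H}
H=H(A,a)=\Big(-i\nabla+\frac{A(x/|x|)}{|x|}\Big)^2+\frac{a(x/|x|)}{|x|^2}\qquad\text{in } L^2(\R^n),\quad n\geq2 .
\end{equation}
Throughout the paper $a\in L^\infty(\Sp^{n-1},\R)$, and $A\in W^{1,\infty}(\Sp^{n-1},\R^n)$ is transversal, that is, $A(\theta)\cdot\theta=0$. We assume that the lowest eigenvalue of the angular operator $L=(-i\nabla_{\Sp^{n-1}}+A)^2+a$ satisfies
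\begin{equation}\label{hardy}
\mu_1(A,a)>-\frac{(n-2)^2}{4}.
\end{equation}
Then $H\geq c|x|^{-2}$ on $C_c^\infty(\R^n\setminus\{0\})$ for some $c>0$, and we take the Friedrichs extension.

The linear group $e^{-itH}$ has been studied extensively. Strichartz estimates are due to Burq, Planchon, Stalker and Tahvildar-Zadeh \cite{BPST} for $A=0$, and to Jia and Zhang \cite{JZ} for smooth $(A,a)$ and $n\geq3$. Fanelli, Felli, Fontelos and Primo \cite{F1,F2} proved $L^1\to L^\infty$ decay in the plane, and for the repulsive inverse square potential in $\R^3$. Fanelli, Grillo and Kova\v r\'{\i}k \cite{FGK} showed that this decay, whenever it holds, improves in weighted spaces if $\mu_1>0$.

A main purpose of such estimates is to decide whether dispersion survives a nonlinear interaction. The power which preserves all the symmetries of the linear flow, including the pseudoconformal one behind the representation formula used in \cite{F1,F2,FGK}, is the mass critical one:
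\begin{equation}\label{nls}
i\partial_tu=Hu+\kappa F(u),\qquad F(u)=|u|^{4/n}u,\qquad u(0)=u_0\in L^2(\R^n).
\end{equation}
Here $\kappa=1$ is the defocusing case and $\kappa=-1$ the focusing one. We put $q=2+4/n$ and $M(f)=\|f\|_2^2$. A solution on an interval $I$ is a function in $C(I;L^2)\cap L^q_{\rm loc}(I;L^q)$ satisfying the Duhamel formula.

For $H=-\Delta$ the large data problem was solved by Dodson \cite{D1,D2,D3}, after work on radial data such as \cite{KTV}. He proved that the solution is global and belongs to $L^q(\R^{1+n})$ if $\kappa=1$, or if $\kappa=-1$ and $M(u_0)<M(Q)$. Here $Q$ is the ground state of $-\Delta Q+Q=Q^{1+4/n}$. With an inverse square potential, scattering in the energy space is known for higher powers and suitable couplings, see \cite{ZZ,KMVZZ,LMM}, and \cite{JL} for recent decay estimates. For \eqref{nls} with this potential, finite energy solutions and minimal mass blow-up are studied in \cite{CG}. We are not aware of a scattering theorem for \eqref{nls} with general large $L^2$ data, even for the inverse square or Aharonov--Bohm hamiltonians.

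To state our result, set $M_*=\infty$ if $\kappa=1$. If $\kappa=-1$, let $M_*>0$ be the largest number such that
\begin{equation}\label{GN}
\frac2q\,\|f\|_q^q\leq\Big(\frac{M(f)}{M_*}\Big)^{2/n}\|H^{1/2}f\|_2^2\qquad\forall\ f\in D(H^{1/2}).
\end{equation}

\begin{theorem}\label{main}
Let $n\geq2$, let $H(A,a)$ be as in \eqref{H}, and assume \eqref{hardy}.
\begin{itemize}
\item[(i)] If $M(u_0)\leq m<M_*$, then \eqref{nls} has a unique global solution, and
\[
\|u\|_{L^q(\R^{1+n})}\leq C(n,A,a,m).
\]
Moreover, there exist $u_\pm\in L^2$ such that $\|u(t)-e^{-itH}u_\pm\|_2\to0$ as $t\to\pm\infty$.
\item[(ii)] If $\kappa=-1$, then for every $m>M_*$ there is a datum of mass $m$ whose solution either is not global or does not scatter.
\end{itemize}
\end{theorem}

\begin{remark}\label{thr}
Let $\kappa=-1$. For $H=-\Delta$ one has $M_*=M(Q)$, see \cite{W}. Translating test functions to infinity gives $M_*\leq M(Q)$ in general. If $a\geq0$, equality holds by the diamagnetic inequality.
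\end{remark}

\begin{remark}
No pointwise decay estimate for $e^{-itH}$ is assumed or used. Dodson's theorems are used as an input. We do not treat equality in \eqref{hardy}, nor the mass $m=M_*$.
\end{remark}

\noindent The two model cases read as follows.

\begin{corollary}[Inverse square]
Let $n\geq2$ and $H=-\Delta+a|x|^{-2}$ with a constant $a>-(n-2)^2/4$. Then all $L^2$ solutions of the defocusing equation \eqref{nls} are global and scatter. So do the solutions of the focusing equation with mass less than $M_*$.
\end{corollary}

\begin{corollary}[Aharonov--Bohm]
Let $n=2$, $a=0$ and $A(\theta)=\alpha(-\theta_2,\theta_1)$ with $\alpha\notin\Z$. Then all $L^2$ solutions of $i\partial_tu=Hu+|u|^2u$ are global and scatter. So do the solutions of $i\partial_tu=Hu-|u|^2u$ with $\|u_0\|_2<\|Q\|_2$.
\end{corollary}

The main step is a rigidity theorem. Denote the dilations by
\[
T_\tau f(x)=e^{n\tau/2}f(e^\tau x),\qquad \tau\in\R .
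\]

\begin{theorem}\label{rigid}
Let $u$ be a solution of \eqref{nls} on an interval $I_0$, with $M(u)<M_*$. Suppose that $\{T_{\tau(t)}u(t):t\in I_0\}$ is precompact in $L^2$ for some function $\tau(t)$. Then $u\in L^q(I_0\times\R^n)$.
\end{theorem}

The virial identity is not available for $L^2$ solutions. In \cite{KTV,D1,D2,D3} one has to gain regularity or truncate in frequency, and to distinguish cases according to the behaviour of $\tau(t)$. We use instead a truncated Hilbert transform along the dilation group. It commutes with $T_\tau$, so $\tau(t)$ never enters the proof. Its commutator with $H$ is an exact square, and we show that this square controls the nonlinear error.

Monotone functions of the generator of dilations come from Mourre theory. An exact positive commutator of this kind was used by Soffer \cite{So}. Our treatment of the error is inspired by Dodson's long-time Strichartz estimates. The reduction of Theorem \ref{main} to Theorem \ref{rigid} follows the induction and compactness methods of \cite{B2,KM,TVZ}, with Euclidean solutions inserted far from the singularity as in \cite{KMVZZ}. Here we must also follow fast profiles which cross the singularity and acquire a magnetic phase.

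\section{\bf The linear flow}\label{sec-lin}

We write $r=|x|$. Scalar products are linear in the first entry. Space-time norms refer to a compact interval $I=[t_0,t_1]$ unless otherwise stated, and constants never depend on $I$.

Let $\Gamma_0=r\partial_r+n/2$ be the generator of $T_\tau$. Let $\HH^j$, $j\in\Z$, be the space with norm $\|(1-\Gamma_0^2-\Delta_{\Sp^{n-1}})^{j/2}f\|_2$. Transversality and \eqref{hardy} give
\begin{gather}
rHr=-\Gamma_0^2+L+\tfrac{(n-2)^2}4,\qquad H^{1/2}T_\tau=e^\tau T_\tau H^{1/2},\label{polar}\\
\|H^{1/2}f\|_2\approx\|f/r\|_{\HH^1}\approx\|\nabla f\|_2+\|f/r\|_2 .\label{equiv}
\end{gather}
For $R\geq1$ define
\[
\|f\|_{Y_R}=\inf_{f=f_0+f_1}\big(R^{1/2}\|f_0/r\|_2+R^{-1/2}\|f_1/r\|_{\HH^1}\big),\qquad [u]_R=\|u\|_{L^2(I;Y_R)}.
\]
The dual norm is $\|G\|_{Y_R'}\approx R^{-1/2}\|rG\|_2+R^{1/2}\|rG\|_{\HH^{-1}}$.

Let $\psi_0(\tau)=c\,e^{-\tau}1_{[0,1]}(\tau)$, with $\int\psi_0=1$, and let $\psi(\tau)=\int\psi_0(\tau+s)\psi_0(s)\,ds$. Then $\psi$ is even, Lipschitz, supported in $[-1,1]$, and has integral one. Our main tools are the operators
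\[
B_R=\frac1{2i}\,{\rm p.v.}\!\int\frac{\psi(R\tau)}{\sinh\tau}\,T_\tau\,d\tau,\qquad K_R=\int R\psi_0(R\tau)e^{-\tau}\,T_\tau\,d\tau .
\]
On $L^2$, $B_R$ is self-adjoint and $K_R$ is a contraction. In the variable $\log r$, after conjugation by any power of $r$, $B_R$ is a multiple of a truncated Hilbert transform plus a convolution with a kernel bounded in $L^1$. Hence it is bounded on $L^p(r^bdx)$, for $1<p<\infty$ and $b\in\R$, uniformly in $R$.

Consider the equation
\begin{equation}\label{lin}
i\partial_tu=Hu+G .
\end{equation}

\begin{lemma}\label{comm}
If $u\in C^1(I;L^2)\cap C(I;D(H))$ solves \eqref{lin}, then
\begin{equation}\label{id}
\frac1R\int_I\|H^{1/2}K_Ru\|_2^2\,dt+2\im\int_I\langle G,B_Ru\rangle\,dt=\langle B_Ru,u\rangle\Big|_{t_0}^{t_1}.
\end{equation}
Moreover, $\|f\|_{Y_R}^2\lesssim R^{-1}\|H^{1/2}K_Rf\|_2^2$ for $f\in D(H^{1/2})$.
\end{lemma}

\begin{proof}
By \eqref{polar}, $[H,T_\tau]=2\sinh\tau\;H^{1/2}T_\tau H^{1/2}$. With $K=\int R\psi_0(R\tau)T_\tau\,d\tau$ we obtain
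\[
i[H,B_R]=H^{1/2}\Big(\int\psi(R\tau)T_\tau\,d\tau\Big)H^{1/2}=R^{-1}H^{1/2}K^*KH^{1/2}.
\]
Since $KH^{1/2}=H^{1/2}K_R$, differentiating $\langle B_Ru,u\rangle$ gives \eqref{id}.

Next, $r^{-1}K_Rf=K(f/r)$, and $K=k(-i\Gamma_0/R)$ with $k(s)=c(1-e^{is-1})/(1-is)$. We have $k(0)=1$ and $|k(s)|\approx(1+|s|)^{-1}$, so $|1-k(s)|\lesssim|s\,k(s)|$. Therefore
\[
\|(f-K_Rf)/r\|_2\lesssim R^{-1}\|r^{-1}K_Rf\|_{\HH^1}.
\]
Take $f_1=K_Rf$ in the definition of $Y_R$ and use \eqref{equiv}.
\end{proof}

We compare $H$ with an operator $H_0$. If $n\geq3$, let $H_0=-\Delta$. If $n=2$, let $H_0=-\Delta+r^{-2}P$, where $P$ is the projection on radial functions. In that case, with $\vartheta$ the polar angle,
\begin{equation}\label{H0}
e^{-itH_0}f=e^{it\Delta}(1-P)f+e^{-i\vartheta}e^{it\Delta}(e^{i\vartheta}Pf).
\end{equation}
The operator $H_0$ has the same form domain as $H$, and Lemma \ref{comm} applies to it. Put
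\[
\|u\|_Z=\|r^{-1}(1-\Delta_{\Sp^{n-1}})^{1/4}u\|_{L^2_{t,x}},\qquad E=L^2_tL_x^{2n/(n-2)} .
\]
The space $E$ is used only when $n\geq3$. The symmetric angular operator $r^2(H-H_0)$ maps $H^1(\Sp^{n-1})$ to $L^2$, hence $H^{1/2}$ to $H^{-1/2}$. Thus
\begin{equation}\label{pert}
\|(H-H_0)u\|_{Z'}\lesssim\|u\|_Z .
\end{equation}

The next lemma combines angular smoothing, as in \cite{Su}, with the perturbation scheme of \cite{BPST,BM}. For $X=L^\infty L^2$ we write $X'=L^1L^2$.

\begin{lemma}\label{str}
For $X_1,X_2\in\{L^\infty L^2,L^q_{t,x},E,Z\}$, the solutions of \eqref{lin} satisfy
\begin{equation}\label{strich}
\|u\|_{X_1}\lesssim\|u(t_0)\|_2+\|G\|_{X_2'} .
\end{equation}
The same holds for $H_0$. Moreover, for $X\in\{L^q_{t,x},E\}$,
\begin{equation}\label{flux}
\sup_{R\geq1}\,[u]_R\lesssim\|u(t_0)\|_2+\|G\|_{X'} .
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $u(t_0)$ and $G$ to be test functions supported away from $x=0$. Suppose that $u$ takes values in a spectral subspace of the angular operator on which $\|H^{1/2}f\|_2\gtrsim R\|f/r\|_2$. Then Lemma \ref{comm} and its proof give
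\begin{equation}\label{sector}
R\|u/r\|_{L^2_{t,x}}^2\lesssim\|u\|_{L^\infty L^2}^2+\Big|\int_I\langle G,B_Ru\rangle\,dt\Big| .
\end{equation}
Apply this on the eigenspace of $L$ with eigenvalue $\mu$, with $R=(1+|\mu|)^{1/2}$. Together with the identity for $\frac d{dt}\|u\|_2^2$ it yields
\[
\|u\|^2_{L^\infty L^2}+R\|u/r\|^2_{L^2_{t,x}}\lesssim\|u(t_0)\|_2^2+R^{-1}\|rG\|_{L^2_{t,x}}^2 .
\]
By interpolation $D(|L|^{1/4})=H^{1/2}(\Sp^{n-1})$. Summing over the eigenspaces we get \eqref{strich} for $X_1\in\{L^\infty L^2,Z\}$ and $X_2=Z$. The same argument applies to $H_0$.

For $H_0$, the cases not involving $Z$ follow from the free Strichartz estimates \cite{KT} and \eqref{H0}. Let $X\in\{L^q,E\}$, and let $u_R,G_R$ be the smooth dyadic pieces of $u,G$ at angular frequency $R=1,2,4,\dots$. By \eqref{sector} and the free estimates,
\[
R\|u_R/r\|^2_{L^2_{t,x}}\lesssim\|u_R(t_0)\|_2^2+\|G_R\|_{X'}^2 .
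\]
The exponents of $X'$ lie in $(1,2]$. So the Littlewood--Paley inequality on the sphere (see e.g. \cite{BGT}) and Minkowski's inequality give $\sum_R\|G_R\|_{X'}^2\lesssim\|G\|_{X'}^2$. This proves the case $(X_1,X_2)=(Z,X)$. The case $(X,Z)$ is its dual, and $G\in L^1L^2$ is handled by Minkowski's inequality.

Now let $u$ solve \eqref{lin}, and let $u^0$ solve the same problem for $H_0$. Then $u-u^0$ solves the equation for $H$ with zero datum and forcing $(H-H_0)u^0$. By \eqref{pert} this bounds $\|u\|_Z$. Finally, $u$ solves the equation for $H_0$ with forcing $G+(H-H_0)u$, which gives \eqref{strich}. Estimate \eqref{flux} follows from \eqref{strich} and Lemma \ref{comm}.
\end{proof}

Applying these estimates and \eqref{id} to differences, we see that Lemma \ref{comm} extends to all solutions of \eqref{lin} with $u(t_0)\in L^2$ and $G\in L^{q'}$ or $G\in E'$. The same approximation justifies the duality computations below.

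The local theory of \eqref{nls} depends only on \eqref{strich}, see \cite{C,TVZ}. Thus there is a unique maximal solution, and its mass is conserved. It is global and scatters if and only if its $L^q_{t,x}$ norm is finite, and this norm is $\lesssim\|u_0\|_2$ for small data. We also have the following stability property.

\smallskip
\noindent{\bf (S)} \emph{Let $\tilde u$ solve \eqref{nls} on an interval up to an error $e$, with $\|\tilde u\|_{L^q}\leq C_1$. If $\eps=\|e\|_{L^{q'}+L^1L^2}+\|u(t_0)-\tilde u(t_0)\|_2$ is small in terms of $C_1$, then the solution $u$ exists on that interval, and $\|u-\tilde u\|_{L^\infty L^2\cap L^q}\leq C(C_1)\eps$.}

\section{\bf Proof of Theorem \ref{rigid}}

In this section implicit constants depend only on $n,A,a$ and $M(u)$. Fix a small $\delta>0$. By precompactness and dilation invariance there is $\Lambda\geq1$ such that, for every $t\in I_0$,
\begin{equation}\label{split}
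u(t)=u^\flat+u^\sharp,\qquad\|u^\sharp\|_2\leq\delta,\qquad\|u^\flat\|_{\HH^1}+\|r^{n/2}u^\flat\|_\infty\leq\Lambda .
\end{equation}
We always take $R\geq R_0:=(\Lambda/\delta)^4$. We shall bound $\|u\|_{L^q(I\times\R^n)}$ independently of the compact interval $I\subset I_0$.

\subsection{Regularization at scale $|x|/R$}
For $\sigma=(\tau,O)\in\R\times SO(n)$ put $T_\sigma f(x)=e^{n\tau/2}f(e^\tau O^{-1}x)$, and let $|\sigma|$ be the distance from $\sigma$ to the identity. Let $\Gamma$ denote the family of generators $\Gamma_0$, $x_i\partial_j-x_j\partial_i$.

A \emph{mollifier} is an operator $S=\int\varphi(\sigma)T_\sigma\,d\sigma$, where $\varphi$ is supported in $|\sigma|\lesssim1/R$ and $\|\partial^\alpha\varphi\|_{L^1}\lesssim_\alpha R^{|\alpha|}$. A \emph{filter} is an operator $\Pi=c-S$, where $S$ is a mollifier and the constant $c$ satisfies $|c-\int\varphi|\lesssim1/R$. These operators commute with dilations. They are uniformly bounded on $L^p(r^bdx)$ and on all the spaces $Y_N$. Moreover,
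\begin{equation}\label{moll}
\|S\|_{\HH^i\to\HH^{i+j}}\lesssim R^j\quad(j\geq0),\qquad\|\Pi\|_{\HH^i\to\HH^{i-1}}\lesssim R^{-1}.
\end{equation}
The first bound follows by moving derivatives onto $\varphi$. The second follows by integrating $T_\sigma-1$ along a one-parameter subgroup. The kernel of $B_R$ is odd, so the second bound holds for $B_R$ too. Hence \eqref{split} gives
\begin{equation}\label{small}
\|\Pi u(t)\|_2+\|B_Ru(t)\|_2\lesssim\delta .
\end{equation}

\begin{lemma}\label{filter}
Every filter satisfies
\begin{equation}\label{fil}
R^{1/2}\|r^{-1}\Pi f\|_2+\|[H,\Pi]f\|_{Y_R'}\lesssim\|f\|_{Y_R}.
\end{equation}
Let $X\in\{L^q,E\}$ and $\|h\|_{X'}\leq1$. If $i\partial_t\zeta=H\zeta+h$ and $\zeta(t_1)=0$, then
\begin{equation}\label{dual}
\Big|\int_I\langle\Pi u,h\rangle\,dt\Big|\lesssim\delta+[u]_R+\Big|\int_I\langle\Pi F(u),\zeta\rangle\,dt\Big| .
\end{equation}
\end{lemma}

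\begin{proof}
The bound for $r^{-1}\Pi f$ follows from \eqref{moll}, because $r^{-1}\Pi r$ is a filter. By \eqref{polar}, $rHr=L_2+L_1$. Here $L_2$ is of second order and commutes with every $T_\sigma$, while $L_1=L+\Delta_{\Sp^{n-1}}$ maps $\HH^1\to\HH^0$ and $\HH^0\to\HH^{-1}$. The mollifiers $S_\pm=r^{\mp1}Sr^{\pm1}$ have kernels $e^{\pm\tau}\varphi$, and
\begin{equation}\label{HS}
r[H,S]r=L_2(S_+-S_-)+L_1S_+-S_-L_1 .
\end{equation}
Since $R(S_+-S_-)$ is a mollifier, \eqref{moll} shows that \eqref{HS} maps $\HH^i\to\HH^{-j}$ with norm $O(R^{1-i-j})$, for $i,j\in\{0,1\}$. When $i=j=1$ one first replaces $S_\pm$ by $S_\pm-c$ in the last two terms. This proves \eqref{fil}.

Finally, $\Pi u$ solves \eqref{lin} with $G=\kappa\Pi F(u)+[\Pi,H]u$. Integrating $\frac d{dt}\langle\Pi u,\zeta\rangle$ and using \eqref{small}, \eqref{fil} and Lemma \ref{str}, we obtain \eqref{dual}.
\end{proof}

For each $R$ fix a mollifier $S_0$ whose kernel has integral one, and put
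\[
w=(1-S_0)^2u,\qquad v=u-w,\qquad z=|w|+R^{-1}(|\Gamma v|+|v|).
\]
Then $v$ is a mollification of $u$, and $z$ is a finite sum of terms $|\Pi u|$. We write $\Av g$ for any average of $T_\sigma g$ with respect to a probability measure on $\{|\sigma|\lesssim1/R\}$. Only finitely many operators occur below. We fix $C_0$ so large that all the group elements involved satisfy $|\sigma|\leq C_0/R$, and define
\[
\beta_R^2=\sup_{|\sigma|\leq C_0/R}\int_I\!\int\big(T_\sigma(|v|+|w|)\big)^{4/n}\big(z+|B_Ru|\big)^2dx\,dt .
\]
By H\"older's inequality, $\beta_R^2\lesssim\|u\|^q_{L^q(I\times\R^n)}$ uniformly in $R$.

For $|\sigma|\lesssim1/R$, integration along one-parameter subgroups gives
\begin{equation}\label{diff}
|T_\sigma v-v|\lesssim R|\sigma|\Av z,\qquad |B_Rv|\lesssim R^{-1}\Av|\Gamma v|,\qquad|T_\sigma u-u|\lesssim\Av z .
\end{equation}
Since $T_\sigma F(u)=e^{-2\tau}F(T_\sigma u)$, it follows that
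\begin{equation}\label{PF}
|\Pi F(u)|\lesssim\int|T_\sigma u|^{4/n}\,T_{\sigma'}z\ d\varpi(\sigma,\sigma'),
\end{equation}
where $\varpi$ is a probability measure on $\{|\sigma|+|\sigma'|\lesssim1/R\}$.

\subsection{The virial inequality}

\begin{lemma}\label{virial}
For all $R\geq R_0$,
\begin{equation}\label{vir}
[u]_R^2+R^{-1}\|u\|_{L^q(I\times\R^n)}^q\lesssim\delta+\beta_R^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{id} with $G=\kappa F(u)$. Write
\[
\langle F(u),B_Ru\rangle=\langle F(v),B_Rv\rangle+\langle F(u)-F(v),B_Ru\rangle+\langle B_RF(v),w\rangle .
\]
We have $|F(u)-F(v)|\lesssim(|v|+|w|)^{4/n}|w|$, and
\[
|B_RF(v)|\lesssim R^{-1}\Av|\Gamma_0F(v)|\lesssim\Av(|v|^{4/n}z).
\]
By the Cauchy--Schwarz inequality, the last two terms have time integral $O(\beta_R^2)$. For the first term,
\[
2\im\langle F(v),B_Rv\rangle=\int\frac{\psi(R\tau)}{\sinh\tau}\re\langle F(v),T_\tau v-v\rangle\,d\tau .
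\]
Since $\|T_\tau v\|_q^q=e^{2\tau}\|v\|_q^q$, Taylor's formula gives
\[
\re\langle F(v),T_\tau v-v\rangle=\frac{e^{2\tau}-1}q\|v\|_q^q+O\Big(\int(|v|+|T_\tau v|)^{4/n}|T_\tau v-v|^2dx\Big).
\]
By \eqref{diff}, the remainder has time integral $O(R^2\tau^2\beta_R^2)$. Using also \eqref{small}, we arrive at
\begin{equation}\label{pre}
\frac1R\int_I\Big(\|H^{1/2}K_Ru\|_2^2+\frac{2\kappa}q\big(1+O(R^{-1})\big)\|v\|_q^q\Big)dt\leq C(\delta+\beta_R^2).
\end{equation}
For $0\leq\tau\leq1/R$, the function $|v-e^{-\tau}T_\tau u|$ is bounded both by $|v|+|T_\tau u|$ and by $C\Av z$. Hence, by Minkowski's inequality,
\[
\|v-K_Ru\|_{L^q_{t,x}}^q+\|w\|_{L^q_{t,x}}^q\lesssim\beta_R^2 .
\]
In particular $\|v\|_{L^q}^q\leq(1+\eta)\|K_Ru\|_{L^q}^q+C_\eta\beta_R^2$ for every $\eta>0$. If $\kappa=-1$, we use this together with \eqref{GN} and $M(K_Ru)\leq M(u)<M_*$. For either sign, \eqref{pre} then yields
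\[
R^{-1}\int_I\|H^{1/2}K_Ru\|_2^2\,dt\lesssim\delta+\beta_R^2 .
\]
Lemma \ref{comm} and the Gagliardo--Nirenberg inequality for $K_Ru$ give \eqref{vir}.
\end{proof}

It remains to bound $\beta_{R_0}$ independently of $I$.

\subsection{The case $n\geq3$}
By \eqref{PF} and H\"older's inequality, $\|\Pi F(u)\|_{E'}\lesssim\beta_R$. So \eqref{dual} with $X=E$, \eqref{fil} and \eqref{vir} give
\[
\|z\|_E^2+R\|z/r\|_{L^2_{t,x}}^2\lesssim1+\beta_R^2 .
\]
The same bound holds for $B_Ru=B_Rw+B_Rv$, by \eqref{diff}. According to \eqref{split}, $|v|+|w|$ is at most $C\Lambda r^{-n/2}$ plus a function of $L^2_x$ norm $O(\delta)$. Therefore
\[
\beta_R^2\lesssim\big(\delta^{4/n}+\Lambda^{4/n}R^{-1}\big)(1+\beta_R^2)\lesssim\delta^{4/n}(1+\beta_R^2).
\]
For small $\delta$ we get $\beta_R\leq1$, which proves Theorem \ref{rigid} when $n\geq3$.

\subsection{The case $n=2$}
The endpoint Strichartz estimate is no longer available. We replace it by Bourgain's bilinear estimate, applied on time intervals so short that a wave cannot leave a dyadic annulus. Such short time localizations go back to \cite{ST,BGT}.

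An $R$-\emph{tile} is a set $J\times\{\rho\leq|x|\leq2\rho\}$, where $J\subset I$ is an interval with $|J|\leq\rho^2/R$. Let $\gamma$ be the supremum of the $L^4$ norm of $u$ over all $R_0$-tiles. These include the $R$-tiles for $R\geq R_0$. For each $\rho\in2^\Z$, cut $I$ into intervals of length $\rho^2/R$, the last one possibly shorter. Let $\|G\|_*$ be the $\ell^2$ sum of the $L^{4/3}$ norms of $G$ over the resulting tiles. Finally, with a fixed $C_1\gg C_0$, put
\[
v^*(t,x)=\sup_{|x'-x|\leq C_1|x|/R}\big(|v|+R^{-1}|\Gamma v|\big)(t,x').
\]

\begin{lemma}\label{planar}
Assume that $\gamma\leq1$. Then $\gamma\lesssim\delta+\gamma^3+\|w\|_{L^4_{t,x}}$, where $w$ is taken with $R=R_0$. Moreover, if $R\geq R_0$, $\Pi$ is a filter and $i\partial_tf=Hf+G$, then
\begin{equation}\label{bil}
\|v^*\,\Pi f\|_{L^2_{t,x}}\lesssim\gamma^{1/2}\Big(\|\Pi f(t_0)\|_2+\sup_{N\geq R}[f]_N+\|\Pi G\|_*\Big).
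\end{equation}
\end{lemma}

\begin{proof}
All the quantities involved are scale invariant. We therefore work on the annulus $1\leq|x|\leq2$, and sum over dyadic annuli at the end. Let $\chi\in C_c^\infty(\R^2\setminus\{0\})$ equal one for $1/2\leq|x|\leq4$, and let $\Omega$ be an annulus containing its support. For an interval $J$ put
\[
\|g\|_{\mathcal S(J)}=\inf_{t\in J}\|g(t)\|_2+\|(i\partial_t+\Delta)g\|_{(L^1L^2+L^{4/3})(J)} .
\]
This quantity controls $\|g\|_{L^4(J\times\R^2)}$.

\emph{Step 1.} Write $v=Su$ and $V=\chi v$, and let $J\subset I$, $|J|\leq1/R$. Then
\[
(i\partial_t+\Delta)V=\kappa\chi SF(u)+\mathcal Ru,\qquad\mathcal R=[\Delta,\chi]S+\chi[\Delta,S]+\chi S(H+\Delta).
\]
As in \eqref{HS}, $\|\nabla^j\mathcal Rg\|_2\lesssim R^j\min(R\|g\|_2,\|g\|_{\HH^1})$. By \eqref{split}, for $j\leq4$,
\[
\|\nabla^j\mathcal Ru\|_{L^1(J;L^2)}\lesssim R^j\delta,\qquad\|\nabla^j\chi SF(u)\|_{L^{4/3}(J\times\R^2)}\lesssim R^j\gamma^3 .
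\]
Consequently
\begin{equation}\label{VS}
\|\nabla^jV\|_{\mathcal S(J)}\lesssim R^j,\qquad j\leq4 .
\end{equation}
At a fixed time we have $\|\chi Su^\sharp\|_2\lesssim\delta$ and $\|\chi Su^\flat\|_{H^1}\lesssim\Lambda$. By the Strichartz and Sobolev inequalities, the free evolution of their sum has $L^4(J\times\R^2)$ norm $\lesssim\delta+\Lambda R^{-1/4}\lesssim\delta$. Thus $\|V\|_{L^4(J\times\R^2)}\lesssim\delta+\gamma^3$, which proves the first assertion.

\emph{Step 2.} Let $P_N$, $N=R,2R,4R,\dots$, be Euclidean Littlewood--Paley projections, where $P_R$ contains all frequencies $\lesssim R$. On our annulus, Sobolev's inequality gives
\[
v^*(t,x)^2\lesssim V^*(t,x)^2:=\sum_{j\leq3}R^{2-2j}\int_{|y|\leq C/R}|\nabla^jV(t,x+y)|^2dy .
\]
We claim that, for $|J|\leq1/R$ and any $g$,
\begin{equation}\label{loc}
\|V^*P_Ng\|_{L^2(J\times\R^2)}\lesssim\min\{\gamma,(R/N)^{1/2}\}\,\|P_Ng\|_{\mathcal S(J)} .
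\end{equation}
The first bound is H\"older's inequality, since $\|V^*\|_{L^4(J\times\R^2)}\lesssim\gamma$. For the second, recall from \cite{B1} that the product of two free waves of unit mass, with frequencies $\lesssim N_1$ and $\approx N$, has $L^2(\R^{1+2})$ norm $\lesssim(N_1/N)^{1/2}$. Summing over $N_1\geq R$, we get
\[
\|e^{it\Delta}g_1\ e^{it\Delta}P_Ng_2\|_{L^2}\lesssim(R/N)^{1/2}\big(\|g_1\|_2+R^{-1}\|\nabla g_1\|_2\big)\|P_Ng_2\|_2 .
\]
This extends to $\mathcal S(J)$, one factor at a time. One uses Minkowski's inequality for forcing in $L^1L^2$, and the Christ--Kiselev lemma \cite{CK} for forcing in $L^{4/3}$. Applying the result to the translates of $\nabla^jV$ and using \eqref{VS}, we obtain \eqref{loc}.

\emph{Step 3.} Take $g=\chi\Pi f$. Then $(i\partial_t+\Delta)g=\chi\Pi G+G_1$, where
\[
G_1=\big([\Delta,\chi]+\chi(H+\Delta)\big)\Pi f+\chi[\Pi,H]f .
\]
Cut $I$ into intervals $J$ with lengths between $1/(2N)$ and $1/N$. Then
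\[
\|P_Ng\|_{\mathcal S(J)}\lesssim N^{1/2}\|P_Ng\|_{L^2(J)}+N^{-1/2}\|P_NG_1\|_{L^2(J)}+\|\chi\Pi G\|_{L^{4/3}(J)},
\]
with norms taken on $J\times\R^2$. If $I$ is too short for this, take $J=I$ and replace the first term by $\|g(t_0)\|_2$.

The operator in parentheses in $G_1$ maps $L^2\to H^{-1}$ and $H^1\to L^2$. Split $\Pi f=f_0+f_1$ arbitrarily, except that $f_1=0$ if $N=R$. At each time,
\begin{multline*}
N^{1/2}\|P_Ng\|_2+N^{-1/2}\|P_NG_1\|_2\\
\lesssim N^{1/2}\|f_0\|_{L^2(\Omega)}+N^{-1/2}\|f_1\|_{H^1(\Omega)}+R^{-1/2}\|[\Pi,H]f\|_{L^2(\Omega)} .
\end{multline*}
Insert these bounds in \eqref{loc}, and sum the squares over $J$ and over the dyadic annuli. Here we use $\ell^{4/3}\subset\ell^2$ inside each tile, \eqref{fil}, and $[\Pi f]_N\lesssim[f]_N$. The total contribution of a given $N$ is then at most
\[
C\gamma^{1/2}(R/N)^{1/4}\big(\|\Pi f(t_0)\|_2+[f]_N+[f]_R+\|\Pi G\|_*\big).
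\]
Summation over $N$ gives \eqref{bil}.
\end{proof}

\begin{proof}[\bf End of the proof of Theorem \ref{rigid}]
Let $\beta=\sup_{R\geq R_0}\beta_R$ and $b=\delta^{1/2}+\beta$, and suppose that $\beta+\gamma\leq1$. By \eqref{vir}, $[u]_N\lesssim b$ for all $N\geq R_0$. By \eqref{PF} and H\"older's inequality on each tile, $\|\Pi F(u)\|_*\lesssim\gamma\beta$. Thus \eqref{bil} gives
\begin{equation}\label{a1}
\|v^*z\|_{L^2}\lesssim\gamma^{1/2}b .
\end{equation}
Next apply \eqref{dual} with $X=L^4$ and $\Pi=(1-S_0)^2$. Put $\zeta'=(1-S_0^*)\zeta$. By \eqref{bil} and \eqref{flux}, $\|v^*\zeta'\|_{L^2}\lesssim1$. Also $\|w\|_{L^4}^2\leq\beta\leq1$ and $|T_\sigma u|\lesssim v^*+|T_\sigma w|$. So \eqref{PF} yields
\[
\Big|\int_I\langle(1-S_0)F(u),\zeta'\rangle\,dt\Big|\lesssim\beta\big(\|v^*\zeta'\|_{L^2}+\|w\|_{L^4}\|\zeta'\|_{L^4}\big)\lesssim\beta .
\]
Therefore
\begin{equation}\label{a2}
\|w\|_{L^4}\lesssim b .
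\end{equation}
Lastly, we have
\begin{equation}\label{a3}
\beta_R\lesssim\|v^*z\|_{L^2}+\|w\|_{L^4}^2 .
\end{equation}
To see this, write $B_Ru=B_Rv+B_Rw$ and expand the product in the definition of $\beta_R$. Every term except $(T_\sigma v)(B_Rw)$ is bounded directly, by \eqref{diff}, a change of variables or H\"older's inequality. For that term, cover $\R^2\setminus\{0\}$ by discs of radius $|x|/R$ with bounded overlap. The values of $B_Rw$ on a disc depend only on $w$ in a fixed enlargement of it. The $L^2$ boundedness of $B_R$ then gives the bound $\|v^*w\|_{L^2}$.

By \eqref{a1}--\eqref{a3} and Lemma \ref{planar},
\[
\beta\lesssim\gamma^{1/2}b+b^2,\qquad\gamma\lesssim b+\gamma^3 .
\]
Hence there is $\eps_0>0$, independent of $\delta$, such that $\beta+\gamma\leq\eps_0$ implies $\beta+\gamma\leq C\delta^{1/2}$. Choose $\delta$ with $C\delta^{1/2}<\eps_0$.

Both $\beta^2$ and $\gamma^4$ are monotone and subadditive in $I$, and are bounded by $C\|u\|^4_{L^4(I\times\R^2)}$. So they depend continuously on $t_1$ and vanish at $t_1=t_0$. It follows that $\beta\leq\eps_0$ for every $I$, and \eqref{vir} concludes the proof.
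\end{proof}

\section{\bf Proof of Theorem \ref{main}}

For $y,\xi\in\R^n$ consider the Galilean transformation
\[
\GG_{y,\xi}U(t,x)=e^{i(\xi\cdot x-|\xi|^2t)}U(t,x-y-2t\xi).
\]
A \emph{frame} is a Galilean transformation followed by a mass preserving parabolic dilation and a time translation. Frames are isometries of $L^q(\R^{1+n})$ and preserve free waves. Dilations and time translations are symmetries of \eqref{nls}, but Galilean transformations are not.

We use two facts about a sequence $(f_k)$ bounded in $L^2$. By local smoothing \cite{V}, $(e^{it\Delta}f_k)$ is precompact in $L^2_{\rm loc}(\R^{1+n})$. By the profile decomposition \cite{MV,BV}, for each $\eps>0$ there are finitely many $\Psi^l\in L^q$ and frames $\mathcal F_k^l$ such that, along a subsequence,
\[
\Big\|e^{it\Delta}f_k-\sum_l\mathcal F_k^l\Psi^l\Big\|_{L^q}\leq\eps .
\]
We pass to subsequences freely below.

\begin{lemma}\label{bubble}
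Let $u_k$ be solutions of \eqref{nls} on intervals $I_k$, extended by zero, and bounded in $L^\infty L^2\cap L^q$. For any frames $\mathcal F_k$, the sequence $\mathcal F_k^{-1}u_k$ is precompact in $L^2_{\rm loc}(\R^{1+n})$. If $\|u_k\|_{L^q}=1$, the frames can be chosen so that it has a nonzero limit point.
\end{lemma}

\begin{proof}
We argue as in the proof of the embedding $V^2\subset U^q$ of Koch and Tataru \cite{KoT}. By Lemma \ref{str}, $\|u_k\|_Z$ is bounded. Cut $I_k$ into $O(\eta^{-2})$ intervals, on each of which $\|u_k\|_Z^2+\|u_k\|_{L^q}^q\leq\eta^2$. On each of them, by \eqref{pert} and Lemma \ref{str}, $u_k$ differs by $O(\eta)$ in $L^q$ from a solution of $i\partial_tu=H_0u$. The total error in $L^q$ is $O(\eta^{1-2/q})$.

By \eqref{H0}, $u_k$ is therefore, up to an arbitrarily small error in $L^q$, a sum of boundedly many terms $m_k\,e^{it\Delta}f_k$. Here $f_k$ is bounded in $L^2$, and $m_k$ is the indicator of a time interval, possibly multiplied by $e^{-i\vartheta}$. In the coordinates of any sequence of frames, $m_k$ converges a.e.\ along a subsequence. This proves the first assertion.

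For the second, apply the profile decomposition to each term and approximate the profiles. We get $|u_k|\leq\sum_l|\mathcal F^l_k\Psi^l|+e_k$, with finitely many $\Psi^l\in C_c(\R^{1+n})$ and $\|e_k\|_{L^q}\leq1/2$. Multiplying by $|u_k|^{q-1}$ and integrating gives
\[
\frac12\leq\sum_l\int|(\mathcal F_k^l)^{-1}u_k|^{q-1}|\Psi^l|\,dx\,dt .
\]
Since $u_k$ is bounded in $L^q$, one of the sequences $(\mathcal F_k^l)^{-1}u_k$ does not tend to zero in $L^2_{\rm loc}$.
\end{proof}

Let $\GG_k=\GG_{y_k,\xi_k}$, $X_k(t)=y_k+2t\xi_k$ and $\bA(x)=|x|^{-1}A(x/|x|)$. The function $\GG_kU$ solves \eqref{nls} if and only if
\begin{equation}\label{moving}
i\partial_tU=\big((-i\nabla+\bA_k)^2+2\xi_k\cdot\bA_k+a_k\big)U+\kappa F(U),
\end{equation}
where $\bA_k$ and $a_k$ are the two potentials in \eqref{H}, evaluated at $x+X_k(t)$. If the curve $t\mapsto x+X_k(t)$ lies on a line at distance $d>0$ from the origin, transversality gives
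\begin{equation}\label{phase}
|2\xi_k\cdot\bA_k|\leq\|A\|_\infty\frac{2|\xi_k|\,d}{|x+X_k(t)|^2},\qquad\int_\R|2\xi_k\cdot\bA_k|\,dt\leq\pi\|A\|_\infty .
\end{equation}

\begin{lemma}\label{escape}
Let $|y_k|+|\xi_k|\to\infty$, $\kappa\in\{0,\pm1\}$ and $s\in\R$. Let $\phi_k\to\phi$ in $L^2$, with $M(\phi)<M(Q)$ if $\kappa=-1$. Then, for large $k$, the solution of \eqref{moving} with $U_k(s)=\phi_k$ is global. The sequence $(U_k)$ is precompact in $L^q(\R^{1+n})$, and $(U_k(t))$ is precompact in $L^2$ for each $t$.
\end{lemma}

\begin{proof}
We first work on a bounded interval $[s,T]$; the backward direction is identical. We may assume that $(y_k,\xi_k)/|(y_k,\xi_k)|$ converges. Then there is a $t_*$ such that $|X_k|\to\infty$ locally uniformly on $\R\setminus\{t_*\}$. By a Euclidean solution we mean a solution of $i\partial_t\Phi=-\Delta\Phi+\kappa F(\Phi)$ of mass $M(\phi)$. By \cite{D1,D2,D3} it is global and lies in $L^q$.

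\emph{Step 1: away from $t_*$.} Let $J\not\ni t_*$ be a compact interval, let $\Phi$ be a Euclidean solution, and let $\theta_k'(t)=2\xi_k\cdot\bA(X_k(t))$. Approximate $\Phi$ in $L^\infty L^2\cap L^q(J)$ by a smooth function $\tilde\Phi$, compactly supported in $x$, which solves the Euclidean equation up to a small error in $L^{q'}+L^1L^2$. When we insert $e^{-i\theta_k}\tilde\Phi$ in \eqref{moving}, the additional error has $L^1L^2$ norm at most
\[
C(\tilde\Phi)\int_J\big(|X_k|^{-1}+|\xi_k||X_k|^{-2}\big)dt\leq\frac{C(\tilde\Phi,J)}{\min_J|X_k|}\longrightarrow0 .
\]
By (S), a solution of \eqref{moving} which starts $\eps$-close to $e^{-i\theta_k}\Phi$ stays $C\eps$-close to it in $L^\infty L^2\cap L^q(J)$, for large $k$. The constant $C$ depends only on $\|\Phi\|_{L^q}$. By \eqref{phase} and Helly's theorem, $e^{-i\theta_k}$ converges pointwise along a subsequence.

\emph{Step 2: short intervals.} For $f\in L^2$, let $\mathcal K(f)$ be the closure in $L^2$ of the set of functions
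\[
x\mapsto\exp\Big(ic-i\int_{x+\ell}\bA\Big)f(x),\qquad c\in\R,\quad\ell\ \text{an oriented segment}.
\]
The line integral is bounded by \eqref{phase}. Its gradient is $O(1/d)$, where $d$ is the distance from the origin to the line containing $x+\ell$. By the Arzel\`a--Ascoli theorem, any sequence of such phases has an a.e.\ convergent subsequence. Hence $\mathcal K(f)$ is compact.

We claim that for every small $\eps$ there is $\eta>0$ such that the following holds for all $k$ and all intervals $J$ with $|J|\leq2\eta$. A solution of \eqref{moving} which is $\eps$-close to $e^{ic}f$ at the left endpoint exists on $J$, has $L^q(J)$ norm $O(\eps)$, and remains $O(\eps)$-close to $\mathcal K(f)$.

To prove it, approximate $f$ by a test function, and remove a thin tube around a line containing $-X_k(\R)$. We obtain $f_k$ with $\|f_k-f\|_2\leq\eps$, bounded in $C^2$ and supported in a fixed ball. On its support $d\geq d_0>0$ and $|x+X_k|\approx1+|X_k|$, uniformly in $k$. Let $\tilde A$ be a smooth transversal approximation of $A$, and put
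\[
\Theta_k(t,x)=\int_{\min J}^t2\xi_k\cdot\tilde\bA(x+X_k(t'))\,dt' .
\]
On the support of $f_k$, the first two spatial derivatives of $\Theta_k$ are bounded uniformly in $k$ and $t$. Apply the pointwise bound in \eqref{phase} to $A-\tilde A$. It shows that $e^{ic-i\Theta_k}f_k$ solves \eqref{moving} up to an $L^1L^2$ error at most
\[
C(f,\eps)\|A-\tilde A\|_\infty+C(f,\eps,\tilde A)\,\eta .
\]
This function has $L^q(J)$ norm at most $C(f,\eps)\eta^{1/q}$. Its distance to $\mathcal K(f)$ is at most $\eps+\pi\|A-\tilde A\|_\infty\|f\|_2$. Choosing first $\tilde A$ and then $\eta$, the claim follows from (S).

\emph{Step 3: gluing.} Let $\Phi$ be the Euclidean solution with $\Phi(s)=\phi$. If $t_*\notin[s,T]$, Step 1 suffices. Otherwise take $f=\Phi(t_*)$, and decrease $\eta$ so that $\|\Phi(t)-f\|_2<\eps$ for $|t-t_*|\leq\eta$. Use Step 1 before time $t_*-\eta$, and Step 2 up to time $t_*+\eta$. Along a subsequence, $U_k(t_*+\eta)$ is $O(\eps)$-close to a fixed element of $\mathcal K(f)$, and we use Step 1 again.

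By (S), the Euclidean solutions with data in the compact set $\mathcal K(f)$ have uniformly bounded $L^q$ norms. So the constants do not depend on $\eps$ or $\eta$. Thus, for each $\eps$, every subsequence of $(U_k)$ has a further subsequence which is $O(\eps)$-close to a convergent one. This holds both in $L^q([s,T]\times\R^n)$ and in $L^2$ at any given time. The assertions on bounded intervals follow.

\emph{Step 4: large times.} On each half-line $\pm t>0$ consider the pseudoconformal transformation
\[
\mathcal Cu(t,x)=|t|^{-n/2}e^{i|x|^2/4t}\,u(-1/t,x/|t|).
\]
It does not act on the angular variable. By \eqref{polar} it is therefore a symmetry of \eqref{nls}, as in the free case. It preserves the mass and the $L^q$ norm. A direct computation gives $\mathcal C\GG_{y,\xi}=e^{ic}\GG_{y',\xi'}\mathcal C$, with $(y',\xi')=\pm(-2\xi,y/2)$ and a real constant $c$. So $\mathcal C$ turns the problem on $[T,\infty)$ into a problem of the same kind on $[-1/T,0)$, with precompact data. This case has been settled. The same applies to $(-\infty,-T]$.
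\end{proof}

\begin{lemma}\label{weak}
Suppose that $(y_k,\xi_k)=0$ for all $k$, or that $|y_k|+|\xi_k|\to\infty$. Let $W_k$ be global solutions of \eqref{moving}, bounded in $L^\infty L^2\cap L^q$, with $W_k(0)\rightharpoonup0$. Then $W_k\to0$ in $L^2_{\rm loc}(\R^{1+n})$.
\end{lemma}

\begin{proof}
By Lemma \ref{bubble} we may assume that $W_k\to W$ in $L^2_{\rm loc}$ and a.e. Then $F(W_k)\rightharpoonup F(W)$ in $L^{q'}$. Let $\mathcal U_k(t,s)$ be the unitary propagator of the linear part of \eqref{moving}. We have
\begin{multline*}
W_k(t)+i\kappa\int_0^t\mathcal U_k(t,s)F(W)\,ds\\
=\mathcal U_k(t,0)W_k(0)-i\kappa\int_0^t\mathcal U_k(t,s)\big(F(W_k)-F(W)\big)ds .
\end{multline*}
Fix $t$ and $\phi\in L^2$. The sequence $\mathcal U_k(0,t)\phi$ is precompact in $L^2$, and $\mathcal U_k(\cdot,t)\phi$ is precompact in $L^q$. This is trivial if $(y_k,\xi_k)=0$, and otherwise it is Lemma \ref{escape} with $\kappa=0$. Hence the right-hand side tends weakly to zero for each $t$. It is also bounded in $L^\infty L^2$. By Lemma \ref{str} and weak lower semicontinuity,
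\[
\|W\|_{L^q([-T,T]\times\R^n)}\leq C\|W\|^{q-1}_{L^q([-T,T]\times\R^n)}\qquad\forall\ T>0 .
\]
Since $q>2$, continuity in $T$ forces $W=0$.
\end{proof}

Let $m_c>0$ be the supremum of those $m$ for which all solutions of mass at most $m$ obey a uniform $L^q$ bound. Part (i) of Theorem \ref{main} says that $m_c\geq M_*$.

\begin{lemma}\label{PS}
Assume that $m_c<M_*$. Let $u_k$ be solutions on intervals containing $0$, with $\limsup M(u_k)\leq m_c$, whose $L^q$ norms on $t\geq0$ and on $t\leq0$ both tend to infinity. Then, for suitable $\tau_k$, a subsequence of $T_{\tau_k}u_k(0)$ converges in $L^2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{bubble} on an interval $[0,b_k]$ where $u_k$ has $L^q$ norm one. Along a subsequence, the convergence holds in $L^2_{\rm loc}(\R^n)$ for a.e.\ time. Choose such a time at which the limit is nonzero. After a dilation and a time translation of $u_k$, we may thus assume that $U_k=\GG_k^{-1}u_k$ satisfies
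\[
U_k(0)\rightharpoonup\phi\neq0 .
\]
The original time $0$ has become a time $s_k\leq0$, and $u_k$ has $L^q$ norm at most one on $[s_k,0]$. If $(y_k,\xi_k)$ is bounded, we absorb its limit into $\phi$ and take $(y_k,\xi_k)=0$. Otherwise we assume that $|y_k|+|\xi_k|\to\infty$.

Suppose that $|y_k|+|\xi_k|\to\infty$, or that $M(\phi)<m_c$. Let $V_k$ and $W_k$ solve \eqref{moving} with data $\phi$ and $U_k(0)-\phi$. The $V_k$ are global and precompact in $L^q$. This follows from Lemma \ref{escape} and Remark \ref{thr} if $|y_k|+|\xi_k|\to\infty$, and from the definition of $m_c$ otherwise. Since
\[
\limsup M(W_k)\leq m_c-M(\phi)<m_c,
\]
the $W_k$ are global and bounded in $L^q$ for large $k$. By Lemma \ref{weak} they tend to zero in $L^p_{\rm loc}$ for all $p<q$. Approximating the limit of $V_k$ by a function in $C_c$, we deduce that
\[
\|F(V_k+W_k)-F(V_k)-F(W_k)\|_{L^{q'}}\lesssim\big\||V_k|^{4/n}|W_k|+|V_k||W_k|^{4/n}\big\|_{L^{q'}}\to0 .
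\]
By (S), $U_k$ is bounded in $L^q$, which is a contradiction.

Hence $(y_k,\xi_k)=0$ and $M(\phi)=m_c$, so that $u_k(0)\to\phi$ in $L^2$. By (S), the maximal solution $U$ with datum $\phi$ has infinite $L^q$ norm in both time directions. Choose $s<0$ such that $U$ has $L^q$ norm $2$ on $[s,0]$. Then $u_k\to U$ in $L^\infty L^2\cap L^q$ on $[s,0]$. It follows that $s_k\in[s,0]$ for large $k$, and $u_k(s_k)$ has a convergent subsequence.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
(i) Suppose that $m_c<M_*$. There are solutions on compact intervals with $\limsup M(u_k)\leq m_c$ and $\|u_k\|_{L^q}\to\infty$. After time translations, Lemma \ref{PS} applies to them. By (S), the limit is the datum of a maximal solution $u$, with $M(u)\leq m_c$, whose $L^q$ norm is infinite in both time directions.

Apply Lemma \ref{PS} to $u(t_k+\cdot)$, for arbitrary times $t_k$ in the lifespan. It shows that the orbit of $u$ is precompact modulo dilations. Theorem \ref{rigid} gives $u\in L^q$, a contradiction. Hence $m_c\geq M_*$. Global existence and scattering follow from the local theory.

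(ii) Let $m>M_*$. By the optimality of $M_*$ in \eqref{GN}, there is $u_0\in D(H^{1/2})$ of mass $m$ such that
\[
\tfrac12\|H^{1/2}u_0\|_2^2-\tfrac1q\|u_0\|_q^q<0 .
\]
Suppose that its solution $u$ is global and scatters, so that $u\in L^q(\R^{1+n})$. Let $u_j$ solve the equation with the same datum and with $F$ replaced by $F_j(u)=\min(|u|,j)^{4/n}u$. Since $F_j$ is globally Lipschitz, $u_j$ is global and conserves its energy, see \cite[Theorem 3.3.1]{C}. This energy is negative for large $j$. The potential energy of $u_j$ is at most $\frac1q\|u_j\|_q^q$ in absolute value, so $\inf_t\|u_j(t)\|_q>0$.

On the other hand, $F_j(u)\to F(u)$ in $L^{q'}$, and (S) holds for $F_j$ uniformly in $j$. Hence $u_j\in L^q(\R^{1+n})$ for large $j$, a contradiction.
\end{proof}

\end{document}
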